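\documentclass[a4paper,reqno,11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\pa{\partial}
\def\d{\mathrm d}
\def\t{\mathbf t}
\def\ve{\mathbf e}
\def\vh{\mathbf h}
\def\O{\mathcal O}
\def\grad{\mathop{\mathrm{grad}}}

\begin{document}
\title{Triple Hurwitz Numbers, Dually Weighted Maps and Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, in every genus, the large degree asymptotics of the number of coverings of the sphere with three branch points when the ramification is bounded and weighted over all three of them. The exponents and the constants are those of pure two-dimensional gravity, for all positive weights. In particular we enumerate asymptotically the maps with bounded vertex and face degrees, and the triangulations of bounded degree. The proof rests on positivity properties of the quantum cohomology of orbifold projective lines.
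\end{abstract}

\section{Introduction and results}

For partitions $\lambda,\mu,\nu\vdash n$, let $h(\lambda,\mu,\nu)$ be the number of triples of permutations of $\{1,\dots,n\}$ which have cycle types $\lambda,\mu,\nu$, have product the identity, and generate a transitive group. The genus $g$ of such a triple is defined by
\be\label{RH}
\ell(\lambda)+\ell(\mu)+\ell(\nu)-n=2-2g.
\ee
Up to conjugation, these triples are the coverings of the sphere branched over three points. Equivalently they are \emph{dessins}, that is, bipartite maps with $n$ edges on a surface of genus $g$. The three partitions list the degrees of the black vertices, of the white vertices and of the faces, the degree of a face being half its perimeter.

Given three sequences of weights $p,q,r$, write $p_\lambda=\prod_ip_{\lambda_i}$ and set
\be\label{Fg}
M_g(n):=\frac1{(n-1)!}\sum_{\lambda,\mu,\nu}h(\lambda,\mu,\nu)\,p_\lambda q_\mu r_\nu,
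\qquad F_g:=\sum_{n\geq1}M_g(n)\frac{Q^n}n,
\ee
where the first sum is subject to \eqref{RH}. Thus $M_g(n)$ is the weighted number of rooted dessins.

The numbers $h(\lambda,\mu,\nu)$ are the connected triple monotone Hurwitz numbers of Gisonni, Grava and Ruzza \cite{GGR} with no transpositions. The Jacobi ensemble sees them only through sums in which two of the partitions are remembered by their lengths. More generally, Toda equations and topological recursion are available when one of the three sequences is constant. With three nontrivial sequences, \eqref{Fg} is the model of \emph{dually weighted graphs} \cite{DI1,KSW1}, to which these tools do not apply.

\subsection{Bounded ramification and universality}

We bound the parts of $\lambda,\mu,\nu$ by integers $a,b,c$, so that $p_k=0$ for $k>a$, and similarly for $q$ and $r$. We always assume
\be
\chi:=\frac1a+\frac1b+\frac1c-1<0.
\ee
This is the range of exponential growth. For $\chi>0$ there are finitely many dessins. For $\chi=0$ the number of parts which are not maximal is bounded, and one is counting flat surfaces \cite{Th,ES}.

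\begin{definition}\label{adm}
The weights are \emph{admissible}, with \emph{period} $d$, if $r_1,\dots,r_c>0$ and one of the following holds.
\begin{itemize}
\item[(A)] Dessins: $p_1,\dots,p_a>0$ and $q_1,\dots,q_b>0$. Here $d=1$.
\item[(B)] Maps: $p_1,\dots,p_a>0$, $b=2$, $q_1=0$, $q_2>0$. Here $d=2$.
\item[(C)] Cubic maps: $a=3$, $b=2$, $p_1=p_2=q_1=0$, $p_3,q_2>0$. Here $d=6$.
\end{itemize}
\end{definition}

In (B) and (C) the white vertices are the midpoints of the edges of an ordinary map with $n/2$ edges. Loops and multiple edges are allowed.

Let $w_0=-1/15$ and $w_g=\frac1{(3g-3)!}\int_{\overline{\mathcal M}_{g,3g-3}}\psi_1^2\cdots\psi_{3g-3}^2$ for $g\geq2$, and put
\be\label{tg}
t_g:=\frac{2\cdot8^{1-g}\,w_g}{\Gamma\bigl(\frac52(g-1)\bigr)}\quad(g\neq1),\qquad t_1:=\frac1{24}.
\ee
These are the map asymptotics constants $t_0=2/\sqrt\pi$, $t_2=7/(4320\sqrt\pi),\dots$ of Bender and Canfield \cite{BC}, which are governed by the first Painlev\'e equation \cite{IZ,GLM}.

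\begin{theorem}\label{main}
For all admissible weights there are constants $\rho,A>0$ such that, for every $g\geq0$,
\be\label{asym}
M_g(n)=\frac d2\,t_g\,(An)^{\frac52(g-1)}\rho^{-n}\left(1+\O(n^{-1/2})\right)
\ee
as $n\to\infty$ along multiples of $d$. Within each family, $\rho$ and $A$ are real analytic functions of the positive weights.
\end{theorem}

The proof is completed in Section \ref{sec5}. Taking all positive weights equal to $1$, and passing to dual maps in case (C), we obtain the following.

\begin{corollary}
Formula \eqref{asym} holds for the number of rooted maps of genus $g$ with $n/2$ edges, vertex degrees at most $a$ and face degrees at most $c$, whenever $\frac1a+\frac1c<\frac12$. It also holds for the number of rooted triangulations of genus $g$ with $n/3$ triangles and vertex degrees at most $c$, for every $c\geq7$.
\end{corollary}

The pattern \eqref{asym} is known for many classes of maps, see \cite{BC,Gao,Ch} and, for mixed valences, the recent work \cite{BGH}. In these classes the degrees of at least one type of cell are unrestricted. Kazakov, Staudacher and Wynter \cite{KSW1,KSW2} solved certain planar dually weighted models by a heuristic saddle point analysis of the character expansion. They predicted that the critical behaviour is that of pure gravity however strongly curvature is penalized, with no transition to a flat phase. Theorem \ref{main} proves this prediction for our families, in all genera. To our knowledge even the planar exponent $n^{-5/2}$ had not been established for them.

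\begin{remark}
We use that all face degrees up to $c$ are allowed. Triangulations with degrees in $\{5,6,7\}$, for instance, are not covered. The constants $\rho$ and $A$ are not obtained in closed form.
\end{remark}

\subsection{Singularity of the free energies}

Write $Q=e^\tau$ and $F:=F_0$, and let $\rho=e^{\tau_c}$ be the radius of convergence of $F$. It is positive, since the number of maps of fixed genus grows exponentially.

\begin{theorem}\label{sing}
For admissible weights, $\rho$ is finite and is the radius of convergence of every $F_g$. The functions
\[
(\tau_c-\tau)^{\frac12}\,\pa_\tau^3F_0,\qquad F_1+\tfrac1{48}\log(\tau_c-\tau),\qquad(\tau_c-\tau)^{\frac52(g-1)}F_g\quad(g\geq2)
\]
are holomorphic in $\sqrt{\tau_c-\tau}$ near $\tau=\tau_c$. There is $A>0$ such that the values at $\tau_c$ of the first and of the last are $A^{-5/2}$ and $8^{1-g}w_gA^{5(g-1)/2}$.
\end{theorem}

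The proof is in Sections \ref{sec4} and \ref{sec5}. We start from the identification, due to Rossi \cite{Ro}, of \eqref{Fg} with the Gromov--Witten potential of an orbifold line. The idea of extracting asymptotics from associativity equations goes back to \cite{DI2}, and was carried out for $\mathbb P^2$ in \cite{Zi,GT}, where there is a single explicit differential equation.

Here the dimension is arbitrary, and several other kinds of singularity must be excluded: blow-up of the second derivatives of $F$, collisions of canonical coordinates, and multicritical points. We do this with two forms of positivity. In Section \ref{sec2} we show that the Frobenius structure has nonnegative coefficients in the variables $p,q,r$. In Section \ref{sec3} we express its periods through three random walks.

\section{Triple Hurwitz numbers and orbifold quantum cohomology}\label{sec2}

The rescaling $p_k\mapsto s^kp_k$ is equivalent to $Q\mapsto sQ$, so we normalize $p_a=q_b=r_c=1$. We refer to $p,q,r$ as the three \emph{legs}. Formul\ae\ are written for the first leg and hold for all three.

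We regard $F_g$ as a function of $\t=(p_0,\tau,p_1,\dots,p_{a-1},q_1,\dots,q_{b-1},r_1,\dots,r_{c-1})$, independent of the auxiliary variable $p_0$. Put $\ve=\pa/\pa p_0$, $\vh=\pa/\pa\tau$ and $\pa_k=\pa/\pa p_k$. The derivative $\pa_a$ in the top weight is determined by $\vh=\sum_{k=1}^akp_k\pa_k$. By \eqref{RH} we have $EF_g=(2-2g)F_g$, where
\be
E=p_0\ve+\chi\vh+\sum_{\rm legs}\sum_{k=1}^{a-1}\Bigl(1-\frac ka\Bigr)p_k\pa_k .
\ee
We fix admissible weights, and denote by $\t(\tau)$ the point with these weights and $p_0=0$.

\subsection{The Frobenius manifold}

Let $\mathbb P^1_{a,b,c}$ be the projective line with orbifold points of orders $a,b,c$. Its Gromov--Witten theory is a homogeneous cohomological field theory \cite{AGV}. We denote the metric by $\eta$, its flat connection by $\nabla$, and the quantum product by $\circ$. Introduce
\be\label{W}
P(x)=\sum_{k=1}^ap_kx^k,\qquad W(x)=p_0+P(x)+\sum_{k\geq1}k\frac{\pa F}{\pa p_k}x^{-k},\qquad f_s=\frac{[x^0]W^s}{\Gamma(s+1)}\quad\bigl(s\in\tfrac1a\mathbb Z_{>0}\bigr).
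\ee
Expansions are at $x=\infty$, and for $k>a$ the derivative is taken in \eqref{Fg} at $p_k=0$. The next statement collects consequences of known results, see in particular \cite{Ro}.

\begin{proposition}\label{frob}
The variables $\t$ are polynomial coordinates on the orbifold cohomology of $\mathbb P^1_{a,b,c}$, with unit $\ve$ and Euler field $E$, and the following hold.
\begin{enumerate}
\item The positive degree part of the genus $g$ primary potential is $F_g$.
\item The tangent spaces to the three legs and the span of $\ve,\vh$ are mutually orthogonal, $\eta(\ve,\vh)=1$, and $\eta(\ve,\ve)=\eta(\vh,\vh)=0$. Identify $\pa_k$ with $x^k$ for $k<a$. On one leg $\eta(v,w)=[x^0]\frac{vw}{xP'}$, and the degree zero part of $\eta(v\circ w,w')$ is $[x^0]\frac{vww'}{xP'}$.
\item The functions $f_s$ with $s\leq1$ are flat, $Ef_s=sf_s$, and
\be\label{TRR}
\nabla_w\grad f_{s+1}=w\circ\grad f_s .
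\ee
For integer $s$ the function $f_s$ is the same for the three legs.
\item Generically, $U:=E\circ$ has simple eigenvalues.
\end{enumerate}
\end{proposition}

\begin{proof}
Degenerate the target into a central $\mathbb P^1$ and three caps carrying the twisted insertions, and apply the degeneration formula \cite{AF}. The central component contributes Hurwitz numbers. Consider a connected cover of the first cap, of genus $g'$, with contact orders $k_j$ and insertions of ages $i_l/a$. Its virtual dimension vanishes only if
\[
\sum_l(1-i_l/a)+\sum_j(1+k_j/a)=2-2g'.
\]
So $g'=0$ and there is one contact point, of order $k\leq a$. The total weight $p_k$ of these covers is a homogeneous polynomial of degree $1-k/a$. Its linear term (its value, if $k=a$) comes from the cover $z\mapsto z^k$ and has positive coefficient. This gives (1).

We now use the mirror theorem \cite{MT}. For coprime $a,b$, the quantum cohomology of $\mathbb P^1_{a,b}$ is the Frobenius manifold of the Laurent polynomials $p_0+\sum_{k\leq a}\tilde p_kx^k+\sum_{k\leq b}\tilde q_k(Q/x)^k$, with $\tilde p_a=\tilde q_b=1$ and primary differential $\d x/x$. To first order $\tilde p_k$ is the coordinate of the sector of age $k/a$.

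For this target $\pa_\tau F$ equals both $\sum p_kq_kQ^k$ and $\sum\tilde p_k\tilde q_kQ^k$. Hence $p_k/\tilde p_k$ and $q_k/\tilde q_k$ are reciprocal positive constants. Comparing three pairwise coprime orders gives $p_k=\tilde p_k$. The residue formul\ae\ of the mirror then give (2), which concerns constant maps only.

For $\mathbb P^1_{a,b}$ the series $W$ is the mirror Laurent polynomial, so the $f_s$ satisfy \eqref{TRR} \cite{Du}. The genus zero one-point descendant series satisfy the same recursion, and homogeneity determines its solution. So the $f_s$ with $s>1$ are these series. By degeneration, such a series is a polynomial in the $p_k$ and $\pa F/\pa p_k$ which depends only on the first cap. Taking $b$ large identifies this polynomial with \eqref{W}. This proves (3), integer $s$ corresponding to the point class.

At $Q=0$ and generic weights, the algebra has a simple factor for each critical point of the three polynomials, and one further factor $\mathbb C[\vh]/\vh^2$. For small $Q$ the latter splits, because $\vh$ acquires the eigenvalues $\pm\sqrt{p_1q_1r_1Q}\,(1+o(1))$. So the product is generically semisimple, and there the eigenvalues of $U$ are local coordinates.
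\end{proof}

Let $N=1-\nabla E$, so that $N+N^*=1$, $N\ve=0$ and $N\vh=\vh$. Let $B=\nabla^2F$ be the Hessian in flat coordinates. By homogeneity,
\be\label{U}
\eta(Uv,w)=\eta(U^0v,w)+B(Nv,w)+B(v,Nw),\qquad\nabla_wU=(w\circ)+[(w\circ),N],
\ee
where $U^0$ is the degree zero part. Differences of points are always taken in flat coordinates.

\subsection{Positivity}

By Proposition \ref{frob}(2), for $1\leq k<a$ we have
\be
L_k:=\grad p_k=\sum_{l\geq1}(k+l)p_{k+l}\pa_l .
\ee
The rule $\nabla_{L_j}L_k=kL_{j+k}$, with $L_k=0$ for $k\geq a$, is metric and torsion-free, so it is the Levi-Civita connection. Equivalently $\nabla_wL_k=k\sum_{l\geq1}w_{k+l}\pa_l$ for $w=\sum_{j<a}w_j\pa_j$. Together with $[L_k,E]=\frac kaL_k$, this gives
\be\label{pos}
NL_k=\sum_{l\geq1}l\,p_{k+l}\pa_l,\qquad B(L_k,w)=\sum_{l\geq1}(k+l)p_{k+l}\,w(\pa_lF)+\sum_{l\geq1}l\,w_{k+l}\,\pa_lF.
\ee
The last sum is absent if $w=\vh$ or if $w$ belongs to another leg. Moreover, reducing $axP$ modulo $xP'$, and adding the component $E(p_{a-1})\vh$, we find at $p_0=0$
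\be\label{top0}
U^0L_{a-1}=\sum_{l=2}^a(a-l+1)p_{l-1}\pa_l .
\ee
All coefficients in \eqref{pos} and \eqref{top0} are nonnegative.

We also need the following strict inequalities at $\t(\tau)$:
\be\label{strict}
\pa_1F>0,\quad L_kF>0\quad\text{on every leg},\qquad L^r_1\frac{\pa F}{\pa p_1}>0,\quad L^r_1\frac{\pa F}{\pa q_1}>0,
\ee
where $L_1^r$ belongs to the third leg. In cases (A) and (B) they follow from the dessins with $n\leq2$. In case (C) use a loop, a loop with a pendant edge, a loop with a pendant half-edge, and two loops joined by an edge.

For a vector $\xi$ put $\xi_0=\eta(\xi,\ve)$, $\xi_\tau=\eta(\xi,\vh)$ and $\xi_k=\eta(\xi,\pa_k)$ for $1\leq k\leq a$. Then
\be\label{xi}
\xi=\xi_\tau\ve+\xi_0\vh+\sum_{\rm legs}\sum_{k=1}^{a-1}\xi_kL_k,\qquad\xi_\tau=\sum_{k=1}^akp_k\xi_k\quad\text{on each leg}.
\ee
Call $\xi\neq0$ \emph{positive} if $\xi_0$ and all the $\xi_k$ are nonnegative.

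\begin{lemma}\label{eig}
Suppose that $B$ is finite at $\t(\tau)$, with $\tau\geq\tau_0$, and that $\xi$ is a positive eigenvector of $U$ with eigenvalue $0<u\leq u_0$. There is a constant $C$, depending only on $\tau_0,u_0$ and the weights, such that
\[
0<\xi_\tau\leq C\xi_1\quad\text{on each leg},\qquad\pa_\tau^2F\leq C.
\]
In particular $\eta(\xi,\xi)>0$. Moreover $\d p_k(\xi)\geq0$ for $1\leq k<a$, with strict inequality if $p_k>0$.
\end{lemma}

\begin{proof}
Pair $U\xi=u\xi$ with $\vh$ and with $L_{a-1}=a\pa_1$. By \eqref{U}--\eqref{top0},
\begin{align}
u\,\xi_\tau&=2\xi_0\,\pa^2_\tau F+\sum_{\rm legs}\sum_{k=1}^{a-1}\xi_k\,(L_k+NL_k)\pa_\tau F,\label{e1}\\
a\,u\,\xi_1&\geq\sum_{l=2}^a(a-l+1)p_{l-1}\xi_l+B(\pa_1,\xi),\label{e2}
\end{align}
and all terms are nonnegative. From \eqref{e1} and \eqref{strict} we get $\xi_\tau>0$.

On the third leg all weights are positive, so \eqref{e2} and \eqref{xi} give $\xi_\tau\leq C\xi^r_1$. On the other legs $B(\pa_1,\xi)\geq\xi_1^r\,L_1^r\pa_1F$, and \eqref{strict} gives $\xi_\tau\leq C\xi_1$.

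Now \eqref{e1} bounds $L_1\pa_\tau F$ on each leg. For $l<a$, the condition $p_l>0$ implies $p_{l+1}>0$, so $p_l\pa_l\pa_\tau F$ is bounded. The identity $E\,\pa_\tau F=2\pa_\tau F$ then bounds $|\chi|\,\pa_\tau^2F$. The last assertions follow from \eqref{xi}.
\end{proof}

\subsection{Decorations}

In cases (B) and (C) some weights vanish, and we shall have to give them small negative or complex values.

\begin{lemma}\label{dec}
For $\tau$ in a bounded set and complex weights near the fixed ones, the series $F_g$ can be regrouped, up to a polynomial in $Q$ and the weights, as $\sum_M\omega_Me^{\Lambda_M(\t)}$. Here $M$ runs over the dessins of genus $g$ whose weight $\omega_M$ at the fixed weights is positive. If $M$ has $n$ edges, then $\Lambda_M$ is holomorphic, is real at real points, is $\O(n)$ uniformly, and $\Lambda_M(\t(\tau))=n\tau$.

If $\xi$ is a vector as in Lemma \ref{eig}, there are $\epsilon,\kappa>0$ such that
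\be\label{cone}
\mathrm{Re}\,\Lambda_M\bigl(\t(\tau)-\delta v\bigr)\leq n\tau-\kappa n\delta+\O(\delta)\qquad\text{for }0<\delta<\epsilon,\ |v-\xi|<\epsilon.
\ee
\end{lemma}

We denote the complex cone of points appearing in \eqref{cone} by $\mathcal K(\tau,\xi)$. If $e^\tau$ does not exceed the radius of convergence of $F_g$, then $F_g$ is holomorphic on this cone.

\begin{proof}
In case (A) there is nothing to regroup. In case (B) delete all dangling half-edges. In case (C) also delete leaves repeatedly and erase the bivalent black vertices. Face degrees only decrease, so with finitely many exceptions the result is a map $M$ of positive weight.

The dessins reducing to $M$ are obtained by decorating its \emph{sites}, which are the corners in case (B) and the edges in case (C). Each site has boundedly many decorations, since face degrees are bounded. Call two sites adjacent if they share a vertex or a face. This graph has bounded degree.

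The ratio of the weight of a decorated map to that of $M$ is a product over the connected clusters of decorated sites. Each decorated site brings at least one small weight. The cluster expansion \cite{KP} shows that the sum over decorations has a holomorphic logarithm of size $\O(n)$.

The first derivatives of $\Lambda_M$ at $\t(\tau)$ in $\tau$ and in the weights are nonnegative. If $p_k>0$, then $\pa_k\Lambda_M=m_k/p_k$, where $m_k$ is the number of parts equal to $k$. By \eqref{RH},
\[
\sum_{\rm legs}\sum_{k<a}(1-k/a)\,m_k=|\chi|n+2-2g.
\]
So \eqref{cone} follows from the last assertion of Lemma \ref{eig} and Taylor's formula.
\end{proof}

\section{Periods and random walks}\label{sec3}

\subsection{A distinguished period}

The equation $W(x)=\zeta$ has $a$ formal solutions $x_j\sim e^{2\pi i(j-1)/a}\zeta^{1/a}$ as $\zeta\to\infty$. By Lagrange inversion, with the appropriate determination of $\log\zeta$,
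\be\label{logx}
a\log x_j=\log\zeta-\sum_{s}\Gamma(s)f_s\,\zeta^{-s}.
\ee
Up to a constant, the sum $\sum_j\log x_j$ equals
\be\label{Y}
\log Y:=\log\zeta-\sum_{m\geq1}(m-1)!\,f_m\,\zeta^{-m},
\ee
which is common to the three legs. By Proposition \ref{frob}(3), the vectors $J=\grad\log x_j$ satisfy
\be\label{GM}
(\zeta-U)\pa_\zeta J=-NJ,\qquad\nabla_wJ=-w\circ\pa_\zeta J,
\ee
and so does $\ve=\grad\tau$. These are the equations for the periods of a Frobenius manifold \cite{Du}. The first one has a regular singularity at infinity, so the series converge for large $\zeta$. The terms with $s\leq1$ show that these vectors span its space of solutions.

The nondegenerate pairing $(J,J')=\eta((\zeta-U)J,J')$ does not depend on $\zeta$. Its values are
\be\label{table}
(\grad\log x_j,\grad\log x_k)=\delta_{jk}-\tfrac1a,\qquad(\grad\log x_j,\ve)=-\tfrac1a,\qquad(\ve,\ve)=-\chi,
\ee
and different legs are orthogonal. The last two values follow from homogeneity. For the others let $\zeta\to\infty$. Then $W$ may be replaced by $P$, and one uses
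\[
\eta\bigl(\grad P(x),\grad P(y)\bigr)=xy\,\frac{P'(x)-P'(y)}{x-y}.
\]

Marking the legs by superscripts, define
\be
\alpha:=\log\frac{x_1^p\,x_1^q\,x_1^r}{Q\,Y},\qquad I:=-\frac1{\sqrt2}\grad\alpha .
\ee
This combination is suggested by the saddle point equation of \cite{KSW1}. By \eqref{table} we have $(I,I)=1$, and
\be\label{perp}
I^\perp\ \text{is spanned by $\ve$ and the vectors $\grad\log x_j$, $j\geq2$, of the three legs.}
\ee
Indeed these vectors are orthogonal to $I$, and together with $\grad\log Y$ they span all solutions.

\subsection{Wiener--Hopf factorization}

At $\t(\tau)$ the coefficients of $W$ are nonnegative, and $m!f_m=[x^0]W^m$ is the weight of the bridges of length $m$ of a random walk. By exponential tilting,
\be\label{u}
u(\tau):=\limsup_{m\to\infty}(m!f_m)^{1/m}=\min_{x>0}W(x).
\ee
The minimum is attained at a unique point $x_+$. For $\tau<\tau_c$ the function $u$ is finite, positive, increasing and log-convex. It is the same for the three legs.

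Call $\tau$ \emph{tame} if $\tau<\tau_c$, or if $\tau=\tau_c<\infty$ and both $u$ and $\pa^2_\tau F$ stay bounded as $\tau\uparrow\tau_c$. In the second case \eqref{u} holds at $\tau_c$ by monotone convergence. Also $B$ and $U$ have limits by Lemma \ref{dec}, and therefore so do the above solutions of the first equation in \eqref{GM}.

For $\tau<\tau_c$, a \emph{nearby point} is a complex point close to $\t(\tau)$. For $\tau=\tau_c$, it is a point $\t(\tau')$ with $\tau'<\tau_c$ close to $\tau_c$, or a complex point sufficiently close to such a point.

\begin{lemma}\label{WH}
Let $\tau$ be tame. For $\zeta>u$ the root $x_1(\zeta)$ is positive and simple, it tends to $x_+$ as $\zeta\downarrow u$, and $Y\geq x_1^a$. There are $x_*>x_+$ and a disc $D$ centered at $u$ such that, for $\zeta\in D$ and at all nearby points, $x_2,\dots,x_a$ continue as the set of all roots of $W(x)=\zeta$ in $|x|>x_*$.
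\end{lemma}

\begin{proof}
For $\zeta\geq u$ we have the Wiener--Hopf factorization $1-W/\zeta=(1-G_+)(1-G_-)$ \cite[Ch.~XII]{Fe}. Here $G_+$ and $G_-$ generate the strict ascending and the weak descending ladder heights. Both have nonnegative coefficients, $G_+$ is a polynomial of degree $a$, and $|G_-|<1$ for $|x|>x_+$.

The walk has a step $-1$ by \eqref{strict}, so the linear coefficient of $G_+$ is positive. Hence $G_+=1$ has a simple positive root, and its other $a-1$ roots have strictly larger modulus. This includes the case $\zeta=u$, where the positive root is $x_+$. The first assertions follow, since $Y=\prod|x_j|$.

The last assertion follows from Rouch\'e's theorem, once we know that $W$ depends continuously on the point, uniformly in $|x|\geq x_*$. Along $\tau'\uparrow\tau_c$ this is monotone convergence. For $\tau<\tau_c$ it suffices to show that \eqref{u} is upper semicontinuous when $\tau$ and all the weights are increased. Indeed the minimizer then stays below $x_*$, and dominated convergence applies.

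By \eqref{TRR}, the series $\Theta(z)=\sum_mz^m\grad f_m$ satisfies $\nabla_w\Theta=z\,w\circ\Theta$. So its exponential type is continuous in $\t$. The type is at least \eqref{u}, because $\ve f_{m+1}=f_m$. At $\t(\tau)$ it equals $u(\tau)$. To see this, note that $\pa_\tau^jf_m(\tau)=\O(f_m(\tau+\epsilon))$ for every $\epsilon>0$, and that \eqref{TRR} gives
\[
\pa_\tau^2f_{m+1}=\eta(\vh\circ\vh,\grad f_m)\geq(L_k\pa_\tau^2F)\,\pa_kf_m,
\]
where $L_k\pa_\tau^2F>0$.
\end{proof}

\subsection{The edge}

The next proposition shows that no other eigenvalue of $U$ interferes with $u$, even at the critical point.

\begin{proposition}\label{edge}
Let $\tau$ be tame. There is a closed disc $D$ centered at $u(\tau)$, with no eigenvalue of $U$ on its boundary, such that at $\t(\tau)$ and at all nearby points $\t$
\be\label{Phi}
I(\zeta,\t)=\frac{\Phi(\zeta,\t)}{\sqrt{\zeta-u(\t)}},\qquad\Phi(\cdot,\t)\ \text{holomorphic on }D .
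\ee
The functions $u,\Phi$ are holomorphic at nearby points and continuous up to $\t(\tau)$. The vector $\Psi:=\Phi(u(\t),\t)$ satisfies $U\Psi=u\Psi$ and $\eta(\Psi,\Psi)=1$, and it is positive at $\t(\tau)$.

If $\tau<\tau_c$, then $\psi:=\eta(\Psi,\ve)>0$ at $\t(\tau)$, and
\be\label{idem}
\psi\;w\circ\Psi=\eta(\Psi,w)\Psi,\qquad\psi\,\d u(w)=\eta(\Psi,w)\qquad\text{for all }w.
\ee
\end{proposition}

\begin{proof}
Take $D$ as in Lemma \ref{WH}, so small that it contains no eigenvalue of $U(\t(\tau))$ other than $u$. At nearby points, continuation along loops in $D$ permutes $x_2,\dots,x_a$. By \eqref{perp} it preserves $I^\perp$. It also preserves the pairing, so it sends $I$ to $\pm I$.

\emph{Generic nearby points.} Suppose that $U$ has simple eigenvalues. At such an eigenvalue $\zeta_0$ the first equation in \eqref{GM} has a residue of rank one and trace $-\frac12$. So either $I$ is holomorphic at $\zeta_0$, or $I=(\zeta-\zeta_0)^{-1/2}(\Psi_0+\O(\zeta-\zeta_0))$ with $U\Psi_0=\zeta_0\Psi_0$. In the second case $(I,I)=1$ gives $\eta(\Psi_0,\Psi_0)=1$. Thus $\det(\zeta-U)\,I\otimes I$ is holomorphic on $D$, and the number of singular points of $I$ in $D$ is
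\be\label{count}
\frac1{2\pi i}\oint_{\pa D}\eta(I,I)\,\d\zeta .
\ee

\emph{The point $\t(\tau)$.} Passing to the limit, $I\otimes I$ is meromorphic on $D$. Hence
\[
I=(\zeta-u)^{k/2}\bigl(\xi+\O(\zeta-u)\bigr),\qquad k\in\mathbb Z,\quad\xi\neq0.
\]
The sums $\sum_{j\geq2}\grad\log x_j$ are holomorphic on $D$. So $I$ differs by a holomorphic function from
\[
-\sqrt2\grad\log Y=\sqrt2\sum_{m\geq1}(m-1)!\,\zeta^{-m}\grad f_m .
\]
The pairings of this series with $\ve$ and with $\pa_1,\dots,\pa_a$ have nonnegative coefficients. By Pringsheim's theorem the first pairing is singular at $u$, so $k/2$ is not a nonnegative integer. Differentiating sufficiently often and letting $\zeta\downarrow u$, we see that $\xi$ or $-\xi$ is positive, and that $\xi$ is positive if $k<0$.

The leading order of \eqref{GM} gives $U\xi=u\xi$, so $\eta(\xi,\xi)>0$ by Lemma \ref{eig}. Pairing \eqref{GM} with $\xi$, and using $\eta(N\xi,\xi)=\frac12\eta(\xi,\xi)$, we get $(k+1)\eta(\xi,\xi)=0$. Hence $k=-1$, and $(I,I)=1$ gives $\eta(\xi,\xi)=1$.

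\emph{Conclusion.} The integral \eqref{count} therefore equals $1$ at $\t(\tau)$, and by continuity at nearby points. So there is a single singular point, $u(\t)=\frac1{2\pi i}\oint\zeta\,\eta(I,I)\,\d\zeta$, and $(\zeta-u(\t))I\otimes I$ is holomorphic on $D$. After shrinking $D$ it does not vanish, which gives \eqref{Phi}.

For $\tau<\tau_c$, the leading order of the second equation in \eqref{GM} is $w\circ\Psi=\d u(w)\Psi$. Pairing with $\ve$ gives \eqref{idem}, and in particular $\psi\neq0$.
\end{proof}

By \eqref{idem}, the vector field $\pi:=\psi\Psi$ is idempotent and $\d u(\pi)=1$. Multiplication by $\pi$ is the orthogonal projector $\Pi$ onto $\Psi$.

\begin{proposition}\label{bound}
The value $\tau_c$ is finite and tame.
\end{proposition}

\begin{proof}
Let $\tau<\tau_c$. Since $\pa_\zeta\alpha=-\ve\alpha=\sqrt2\,\eta(I,\ve)$, formula \eqref{Phi} shows that $\alpha$ is the sum of a function $\alpha_*(\t)$ and an odd function of $\sqrt{\zeta-u(\t)}$. But $\grad\alpha$ is odd, so $\alpha_*$ is constant. At $\zeta=u$, Lemma \ref{WH} gives
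\[
e^{\alpha_*}QY=x_+^p\,x_+^q\,x_+^r\leq Y^{1+\chi},\qquad\text{hence}\qquad x_+^a\leq Y\leq(e^{\alpha_*}Q)^{-1/|\chi|}.
\]
Since $W'(x_+)\geq0$, the negative part of $W$ at $x_+$ is at most $x_+P'(x_+)$. So $u\leq P(x_+)+x_+P'(x_+)$.

Thus $u$ is bounded as $\tau\uparrow\tau_c$. If $\tau_c$ were infinite, $u$ would tend to zero, whereas it is positive and increasing. Finally $\pa_\tau^2F$ is bounded by Lemma \ref{eig} applied to $\Psi$.
\end{proof}

\section{The planar singularity}\label{sec4}

Denote by $\t_c,u_c,\Psi_c$ the values at $\tau_c$, and put $\beta=\eta(\Psi_c,\vh)>0$. We continue the Frobenius manifold beyond $\t_c$ by following the flow of $\pi$.

\subsection{The flow of the idempotent}

Use $u$ as the time of this flow, and denote $u$-derivatives by a dot. From \eqref{GM} and \eqref{Phi},
\be\label{flow}
\dot\Phi=\frac{\Pi N\Phi-\frac12\Phi}{\zeta-u},\qquad\dot\t=\psi\Psi,\qquad\dot H=\Pi .
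\ee
Here $H$ is the Hessian operator of the full genus zero potential, which differs from $B$ by a polynomial in $\t$.

The quantities $\Psi=\Phi(u)$, $\psi$ and $\Pi$ are functions of $(u,\Phi)$, and the numerator in \eqref{flow} vanishes at $\zeta=u$. So \eqref{flow} is a holomorphic ordinary differential equation, with $\Phi$ in the Banach space of bounded holomorphic functions on the interior of $D$. By \eqref{U} we have $\dot U=\Pi+[\Pi,N]$. Hence the other eigenvalues of $U$ are constant along the flow, and
\be\label{Psidot}
(u-U)\dot\Psi=(\tfrac12-N)\Psi .
\ee

By Propositions \ref{edge} and \ref{bound}, the initial data at $\t(\tau)$ converge as $\tau\uparrow\tau_c$. The solutions therefore converge on a fixed disc $|u-u_c|\leq\epsilon$, on which $\Psi$ stays close to $\Psi_c$. We call the limit the \emph{critical trajectory}.

\begin{lemma}\label{ext}
For small $\epsilon$ and $u_c-\epsilon\leq u<u_c$, the critical trajectory lies in $\mathcal K(\tau_c,\Psi_c)$ and has $\psi>0$. Formul\ae\ \eqref{Phi} and \eqref{idem} hold in a neighbourhood of its point $\t^0$ at time $u_c-\epsilon$.
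\end{lemma}

\begin{proof}
Follow the trajectory from $\t(\tau)$ backwards. As long as $\psi\geq0$ it stays in $\mathcal K(\tau,\Psi_c)$, where $F$ is holomorphic. There the first identity in \eqref{idem} persists by analytic continuation, and it prevents $\psi$ from vanishing. In the limit, $\psi\geq0$ on $[u_c-\epsilon,u_c]$.

At fixed $\zeta$ we have $\pa_u\eta(I,\ve)=-\psi\,\eta(\Psi,\pa_\zeta I)$. If $\psi$ vanished identically on the critical trajectory, then $\eta(\Phi,\ve)/\sqrt{\zeta-u}$ would be independent of $u$, and hence zero. This is impossible, because $\pa_\zeta\alpha\sim\chi/\zeta$ at infinity. The first assertion follows.

Idempotents deform uniquely, so $\pi$ and $u$ extend holomorphically to a ball around $\t^0$. The spectrum of $U$ avoids $\pa D$ there, so \eqref{GM} extends $\Phi|_{\pa D}$ to the ball. Its negative Fourier coefficients vanish on the open subset obtained by flowing a neighbourhood of $\t(\tau)$, for $\tau$ close to $\tau_c$. Thus they vanish on the whole ball.
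\end{proof}

Let $T$ be the germ at $\t^0$ of the hypersurface $u=u_c-\epsilon$. Solve \eqref{flow} with initial data on $T$. This makes $\t,B,\Psi$ holomorphic functions on the product $\widetilde M$ of $T$ with a neighbourhood of $[u_c-\epsilon,u_c]$. The point $o=(\t^0,u_c)$ lies over $\t_c$, and the points $\t(\tau)$ lift to points of $\widetilde M$ tending to $o$.

Let $m\geq0$ be the order of vanishing of $\psi$ at $u_c$ along the critical trajectory. On this trajectory $\delta:=|\t-\t_c|$ is of order $(u_c-u)^{m+1}$.

\begin{lemma}\label{rank}
The differential of $\t$ at $o$ maps the tangent space of $T$ isomorphically onto $\Psi_c^\perp$. For $w$ in this space, $w(\psi)=-\eta(w,\dot\Psi)$.
\end{lemma}

\begin{proof}
Let $w$ be the derivative of $\t$ along a coordinate of $T$. Before the critical time we have $[w,\pi]=0$, $w\circ\Psi=0$ and $\eta(w,\Psi)=0$. Applying the identity $\nabla_w(\pi\circ)=\nabla_\pi(w\circ)$ to $\Psi$ gives $\nabla_w\Psi=-w\circ\dot\Psi$. This proves the formula for $w(\psi)$, and shows that
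\be\label{var}
\dot w=-\eta(w,\dot\Psi)\Psi-\psi\,\dot\Psi\circ w .
\ee
It suffices to prove that the coefficients of this linear equation are integrable up to $u_c$.

With the notation of Lemma \ref{dec}, put $S(\delta)=\sum_M\omega_M\rho^nn^2\min(1,n\delta)$. By \eqref{cone}, on the critical trajectory
\[
S(\delta)\leq C\bigl(\pa_\tau^2F(\t_c)-\pa_\tau^2F(\t)\bigr)+\O(\delta)=\O(u_c-u)=\O\bigl(\delta^{\frac1{m+1}}\bigr).
\]
Again by Lemma \ref{dec}, we have $B(\t)-B(\t_c)=\O(S(|\t-\t_c|))$ on the whole complex cone. The cone contains a ball of radius proportional to $\delta$ around each point of the trajectory. By Cauchy's estimate, the third derivatives of $F$ on the trajectory are $\O(\delta^{\frac1{m+1}-1})=\O(1/\psi)$. So the coefficients of \eqref{var} are bounded.
\end{proof}

\subsection{Exclusion of multicritical points}

\begin{proposition}\label{fold}
We have $m=1$.
\end{proposition}

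\begin{proof}
If $m=0$, then $\t$ is a local biholomorphism at $o$ by Lemma \ref{rank}. Thus $F$ continues through $\tau_c$, contrary to Pringsheim's theorem.

Write $\t=\t_c+v-\theta\vh/\beta$ with $v\in\Psi_c^\perp$, and put $s=u_c-u$. By Lemma \ref{rank}, $(s,v)$ are coordinates at $o$. By \eqref{flow}, $\pa_s\theta$ is $\psi$ times a holomorphic function equal to $1$ at $o$. Therefore, for some $\kappa>0$,
\be\label{local}
\theta=\kappa s^{m+1}+\sigma(v)\,s+\O\bigl(|s|^{m+2}+|v||s|^2+|v|^2\bigr),\qquad\sigma(v)=-\eta(v,\dot\Psi(o)).
\ee
The function $G=\pa_\tau^2F$ satisfies $G=G(o)-\beta^2s+\O(|s|^2+|v|)$.

The linear form $\sigma$ is not zero. Otherwise $\dot\Psi(o)$, which is orthogonal to $\Psi_c$, would vanish. Then \eqref{Psidot} would give $N\Psi_c=\frac12\Psi_c$. This is false, because $\eta(N\Psi_c,\vh)=0$ and $\beta>0$.

By Lemma \ref{dec}, $G$ is, up to a polynomial, a sum of terms $\omega_Mn^2e^{\tilde\Lambda_M}$, where $\tilde\Lambda_M$ is real with second derivatives $\O(n)$. So at $\t(\tau)$, for real $w$,
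\be\label{convex}
\nabla^2G(w,w)\geq-C\,|w|^2\,\pa_\tau G .
\ee

Suppose that $m\geq2$. Rescale $s,\theta,v$ by $\varepsilon,\varepsilon^{m+1},\varepsilon^m$ and let $\varepsilon\to0$. The error in \eqref{local} disappears, and near $(\theta,v)=(1,0)$ the function $(G-G(o))/\varepsilon$ tends to $-\beta^2s(\theta,\sigma)$, where $\kappa s^{m+1}+\sigma s=\theta$. Since $\pa_\tau G=\O(\varepsilon^{-m})$, the right side of \eqref{convex} becomes $\O(\varepsilon^{m-1})$ after rescaling. Hence the Hessian of $s(\theta,\sigma)$ is semidefinite at $(1,0)$.

However $s_\sigma=-ss_\theta$, which gives $s_{\theta\theta}s_{\sigma\sigma}-s_{\theta\sigma}^2=-s_\theta^4<0$. This is a contradiction.
\end{proof}

Thus $\t$ has a simple fold along the smooth hypersurface $\{\psi=0\}$. Put $\gamma=-\dot\psi(o)>0$. Over the line $\t(\tau)$, every holomorphic function on $\widetilde M$ is holomorphic in $\sqrt{\tau_c-\tau}$. Since $\beta(\tau_c-\tau)\sim\gamma s^2/2$, we obtain
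\be\label{A}
\psi^2\sim2\gamma\beta(\tau_c-\tau),\qquad\pa_\tau^3F\sim A^{-5/2}(\tau_c-\tau)^{-1/2},\qquad A:=\frac{(2\gamma)^{1/5}}\beta .
\ee
This proves Theorem \ref{sing} in genus zero.

\begin{corollary}\label{analytic}
Within each family, $\tau_c$ and $A$ are real analytic in the positive weights. Moreover $\tau_c$ is strictly decreasing in $r_1$, and in $p_1$ in cases (A) and (B).
\end{corollary}

\begin{proof}
The image of the fold is a real analytic graph $\tau=\tau_*(p,q,r)$, with tangent space $\Psi_c^\perp$ at $\t_c$. Take admissible weights near the given ones. By Lemma \ref{dec}, $F$ converges until $\tau$ is close to $\tau_*$. It then continues along the real axis up to $\tau_*$, where it is singular. By Pringsheim's theorem $\tau_c=\tau_*$. Finally $\pa_1\tau_*=-\eta(\Psi_c,\pa_1)/\beta<0$ by Lemma \ref{eig}.
\end{proof}

\section{Higher genus and asymptotics}\label{sec5}

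\subsection{Proof of Theorem \ref{sing}}

We use Givental's formula \cite{Gi}, proved by Teleman \cite{Te} for homogeneous semisimple theories. Let $u_i$ be the canonical coordinates, $\Psi_i$ the normalized idempotents, and $\psi_i=\eta(\Psi_i,\ve)$. Let $R(z)=1+R_1z+\cdots$ be the $R$-matrix. Its entries are polynomials in the components of the $\Psi_i$ and their derivatives in the $u_j$. Indeed flatness gives the off-diagonal part of $R_{k+1}$ by differentiating $R_k$, and homogeneity gives the diagonal part.

In genus one the formula is
\be\label{F1}
\d F_1=-\frac1{24}\sum_i\d\log\psi_i+\frac12\sum_i(R_1)_{ii}\,\d u_i+\mathrm{const}\cdot\d\tau .
\ee
For $g\geq2$ it expresses $F_g$ as a sum over stable graphs, with edge weights polynomial in the $R_k$. A vertex of genus $g'$, valence $n'$ and label $i$ contributes
\be\label{vertex}
\sum_{k\geq0}\frac{\psi_i^{\,2-2g'-n'-k}}{k!}\Bigl\langle\tau_{d_1}\cdots\tau_{d_{n'}}\Bigl(\sum_{j\geq2}T_{i,j}\tau_j\Bigr)^k\Bigr\rangle_{g'} .
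\ee
The brackets are intersection numbers of cotangent classes, and $\sum_jT_{i,j}z^j$ is the $i$-th component of $z(\ve-R(z)^{-1}\ve)$. Flatness gives $T_{i,2}=-\pa\psi_i/\pa u_i+(R_1)_{ii}\psi_i$.

By Proposition \ref{frob}(4), the theorem applies over the algebraic closure of the field of fractions of $\mathbb C[p,q,r][[Q]]$. So $F_g$ (or $\d F_1$) is a rational function of $\t$ and finitely many derivatives of $F$. It therefore continues meromorphically wherever $F$ is holomorphic, and also to $\widetilde M$.

Where $F$ is holomorphic, the poles of $F_g$ lie on the \emph{caustic}, the hypersurface on which the product is not semisimple. The idempotent $\pi$ splits the multiplication locally as a product \cite[Thm.~2.11]{He}. So each component of the caustic is a union of integral curves of $\pi$.

\emph{The radius of convergence.} Suppose that the radius of convergence of $F_g$ is $e^\tau$ with $\tau<\tau_c$. By Pringsheim's theorem, $\t(\tau)$ lies on the polar set of $F_g$. So does the integral curve of $\pi$ through it. But this curve enters the cone $\mathcal K(\tau,\Psi)$, where $F_g$ is holomorphic by Lemma \ref{dec}. Hence the radius is at least $\rho$, and $F_g$ is holomorphic on $\mathcal K(\tau_c,\Psi_c)$.

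\emph{The polar set in $\widetilde M$.} Over a semisimple point of $T$, the functions $u=u_1,u_2,\dots$ are coordinates on $\widetilde M$. For $j\neq1$ the vectors $\pa\t/\pa u_j=\psi_j\Psi_j$ are holomorphic and mutually orthogonal. Near $o$ they form a basis of $\Psi^\perp$, by Lemma \ref{rank}. So $\psi_j\neq0$ for $j\neq1$, and all the $\Psi_j$ and $R_k$ are holomorphic, also on the fold.

Hence the poles of $F_g$ near $o$ lie on $\{\psi=0\}$ or over the caustic of $T$. A polar component of the second kind through $o$ would contain the critical trajectory. This is impossible, since the trajectory lies in the cone. So the only pole is along $\{\psi=0\}$.

\emph{The leading term.} We compute it at a generic point of the fold. In \eqref{vertex} we have $k\leq3g'-3+n'$. So a vertex has a pole of order at most $5g'-5+2n'$, and none unless its label is $1$. A graph with $l$ edges thus has a pole of order at most $5g-5-l$.

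The order $5g-5$ arises only from the single vertex with label $1$ and $3g-3$ insertions of $\tau_2$. Therefore $\psi^{5g-5}F_g$ is holomorphic at $o$, and on the fold it equals $w_g(-\dot\psi)^{3g-3}$. By \eqref{A},
\[
F_g\sim w_g\,\gamma^{3g-3}\bigl(2\gamma\beta(\tau_c-\tau)\bigr)^{-\frac52(g-1)}=8^{1-g}w_g\Bigl(\frac A{\tau_c-\tau}\Bigr)^{\frac52(g-1)} .
\]
In the same way, \eqref{F1} shows that $F_1+\frac1{24}\log\psi$ is holomorphic at $o$. As $w_g>0$ for $g\geq2$, every $F_g$ is singular at $\rho$. \hfill$\square$

\subsection{Aperiodicity}

\begin{lemma}\label{aper}
The series $F_g$ continues holomorphically to every point $Q_0$ with $|Q_0|=\rho$ and $Q_0^d\neq\rho^d$.
\end{lemma}

\begin{proof}
In cases (A) and (B), call \emph{bud} a black vertex of degree one. In case (C), call bud a face of degree one, together with its loop and the edge which carries the loop. Inserting a bud increases $n$ by $d$.

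Let each bud be marked or unmarked, with half of its weight for each choice. Delete the marked buds. In case (C), also prune the resulting trees and erase the bivalent black vertices. With finitely many exceptions we obtain a dessin $M'$ of the same family, of size $n'\geq n/C$.

As in Lemma \ref{dec}, the dessins reducing to $M'$ are decorations of its sites, which in case (A) are the white corners. The weight of a decoration is a product of local factors. It remains positive if the decoration of any site is removed. Call a site \emph{free} if one bud can be inserted there in $M'$. Only free sites can be decorated.

Consider first those $M'$ with fewer than $\epsilon n'$ free sites. Their decorations have at most $C\epsilon n$ marked buds. Giving the marked buds an extra weight $z<1$ amounts to decreasing $p_1$ or $r_1$. By Corollary \ref{analytic} and Theorem \ref{sing}, this raises the radius of convergence to some $\rho'>\rho$. So this part of $F_g$ converges for $|Q|<\rho'z^{C\epsilon}$, which exceeds $\rho$ for small $\epsilon$.

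For any other $M'$, choose $\epsilon'n'$ free sites far apart from each other. Around each, take the block formed by the site and its neighbours. Fix the decorations outside the blocks. The sum over the remaining decorations is then a product over the blocks of polynomials in $Q$ with nonnegative coefficients, taken from a finite list.

If the product is nonzero, each factor contains the terms $1$ and $Q^d$. They come from the empty block and from a single bud at its center. So for $Q$ near $Q_0$, the modulus of each factor is at most $1-\kappa$ times its value at $|Q|$, for some $\kappa>0$. We gain a factor $(1-\kappa)^{\epsilon'n'}$, and the sum over $M'$ converges uniformly near $Q_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The series $F_g$ is a function of $Q^d$. By Theorem \ref{sing} and Lemma \ref{aper}, its only singularity on the circle of convergence is $Q^d=\rho^d$, and it continues to a slit neighbourhood of that point. Singularity analysis \cite[Ch.~VI]{FS} therefore applies. For $n$ divisible by $d$ it gives, with relative error $\O(n^{-1/2})$,
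\[
M_1(n)\sim\frac d{48}\,\rho^{-n},\qquad M_g(n)\sim d\,\frac{8^{1-g}w_g}{\Gamma\bigl(\frac52(g-1)\bigr)}\,(An)^{\frac52(g-1)}\rho^{-n}\quad(g\neq1).
\]
By \eqref{tg} this is \eqref{asym}. The analyticity of $\rho$ and $A$ is Corollary \ref{analytic}. \hfill$\square$

\begin{thebibliography}{99}\small
\bibitem{AF} D. Abramovich, B. Fantechi, Orbifold techniques in degeneration formulas, Ann. Sc. Norm. Super. Pisa 16 (2016).
\bibitem{AGV} D. Abramovich, T. Graber, A. Vistoli, Gromov--Witten theory of Deligne--Mumford stacks, Amer. J. Math. 130 (2008).
\bibitem{BGH} A. Barhoumi, R. Gharakhloo, N. Hayford, Universal asymptotics and exact enumeration of Eulerian maps, arXiv:2607.14342.
\bibitem{BC} E. Bender, E. Canfield, The asymptotic number of rooted maps on a surface, J. Combin. Theory A 43 (1986).
\bibitem{Ch} G. Chapuy, Asymptotic enumeration of constellations and related families of maps on orientable surfaces, Combin. Probab. Comput. 18 (2009).
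\bibitem{DI1} P. Di Francesco, C. Itzykson, A generating function for fatgraphs, Ann. Inst. H. Poincar\'e 59 (1993).
\bibitem{DI2} P. Di Francesco, C. Itzykson, Quantum intersection rings, in The Moduli Space of Curves, Birkh\"auser, 1995.
\bibitem{Du} B. Dubrovin, Geometry of 2D topological field theories, Lecture Notes in Math. 1620 (1996).
\bibitem{ES} P. Engel, P. Smillie, The number of convex tilings of the sphere by triangles, squares, or hexagons, Geom. Topol. 22 (2018).
\bibitem{Fe} W. Feller, An Introduction to Probability Theory and Its Applications, Vol. II, Wiley, 1971.
\bibitem{FS} P. Flajolet, R. Sedgewick, Analytic Combinatorics, Cambridge University Press, 2009.
\bibitem{Gao} Z. Gao, A pattern for the asymptotic number of rooted maps on surfaces, J. Combin. Theory A 64 (1993).
\bibitem{GLM} S. Garoufalidis, T. L\^e, M. Mari\~no, Analyticity of the free energy of a closed 3-manifold, SIGMA 4 (2008).
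\bibitem{GGR} M. Gisonni, T. Grava, G. Ruzza, Jacobi ensemble, Hurwitz numbers and Wilson polynomials, arXiv:2011.04082.
\bibitem{Gi} A. Givental, Semisimple Frobenius structures at higher genus, Int. Math. Res. Not. (2001).
\bibitem{GT} S. Guo, G. Tian, Asymptotics of enumerative invariants in $\mathbb{CP}^2$, preprint (2016).
\bibitem{He} C. Hertling, Frobenius Manifolds and Moduli Spaces for Singularities, Cambridge University Press, 2002.
\bibitem{IZ} C. Itzykson, J.-B. Zuber, Combinatorics of the modular group II, Internat. J. Modern Phys. A 7 (1992).
\bibitem{KSW1} V. Kazakov, M. Staudacher, T. Wynter, Character expansion methods for matrix models of dually weighted graphs, Comm. Math. Phys. 177 (1996).
\bibitem{KSW2} V. Kazakov, M. Staudacher, T. Wynter, Exact solution of discrete two-dimensional $R^2$ gravity, Nuclear Phys. B 471 (1996).
\bibitem{KP} R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, Comm. Math. Phys. 103 (1986).
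\bibitem{MT} T. Milanov, H.-H. Tseng, The spaces of Laurent polynomials, Gromov--Witten theory of $\mathbb P^1$-orbifolds, and integrable hierarchies, J. Reine Angew. Math. 622 (2008).
\bibitem{Ro} P. Rossi, Gromov--Witten theory of orbicurves, the space of tri-polynomials and symplectic field theory of Seifert fibrations, Math. Ann. 348 (2010).
\bibitem{Te} C. Teleman, The structure of 2D semi-simple field theories, Invent. Math. 188 (2012).
\bibitem{Th} W. Thurston, Shapes of polyhedra and triangulations of the sphere, Geom. Topol. Monogr. 1 (1998).
\bibitem{Zi} A. Zinger, Some conjectures on the asymptotic behavior of Gromov--Witten invariants, preprint (2016).
\end{thebibliography}
\end{document}
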